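\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\bf\large Nonclassical Solutions of Fully Nonlinear\\[1mm] Nonlocal Elliptic Equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that viscosity solutions of translation invariant, uniformly elliptic integro-differential equations of order $2s\in(1,2)$ need not be classical. For every $n\ge1$ and all $s,\beta\in(0,1)$, we construct an Isaacs operator $I$ of order $2s$ with smooth kernels and a bounded solution of $Iu=0$ in the unit ball of $\R^n$ which is not of class $C^{1,\beta}$ in any open subset of the ball. For $s>\frac12$, the integrals entering the equation can be made to diverge on a dense $G_\delta$ set. Hence the interior $C^{1,\alpha}$ theorem of Caffarelli and Silvestre is optimal already on the real line. For every $s>\frac12$ and all sufficiently large $n$, we also obtain a nonclassical solution of an equation built from finitely many smooth homogeneous kernels.
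\end{abstract}

\section{Introduction and main results}

Over the last two decades, the regularity theory of nonlinear integro-differential equations has been developed in close analogy with that of second order equations, see e.g.\ \cite{CS1,CS2,CS3,K,S1,S2} and the monograph \cite{FR}. Its building blocks are the linear operators
\[
Lu(x)=\int_{\R^n}\delta u(x,h)K(h)\,dh,\qquad \delta u(x,h):=u(x+h)+u(x-h)-2u(x),
\]
where the kernel $K$ is even and satisfies, for some $s\in(0,1)$ and $\Lambda\ge1$,
\begin{equation}\label{ell}
|h|^{-n-2s}\le K(h)\le\Lambda|h|^{-n-2s}.
\end{equation}
We call a family of such kernels \emph{smooth} if there are constants $C_j$, common to the whole family, with
\begin{equation}\label{smooth}
|\nabla^jK(h)|\le C_j|h|^{-n-2s-j}\qquad\text{for $h\ne0$ and $j\ge1$.}
\end{equation}
An \emph{Isaacs operator} is an operator of the form
\begin{equation}\label{isaacs}
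Iu(x)=\sup_{a}\,\inf_{b}\,\bigl(L_{ab}u(x)+c_{ab}\bigr)\qquad\text{with}\quad I0=0,
\end{equation}
where the $c_{ab}$ are constants and all kernels satisfy \eqref{ell} with the same $\Lambda$. These operators are translation invariant and uniformly elliptic in the sense of \cite{CS1}. Solutions are understood as follows.

\begin{definition}\label{def-visc}
A bounded continuous function $u:\R^n\to\R$ is a viscosity solution of $Iu=0$ in an open set $\Omega$ if the following holds for every $x\in\Omega$ and every bounded measurable function $v$ which is of class $C^2$ near $x$ and satisfies $v(x)=u(x)$: if $v\ge u$ in $\R^n$, then $Iv(x)\ge0$, and if $v\le u$ in $\R^n$, then $Iv(x)\le0$.
\end{definition}

The integrals $L_{ab}u(x)$ converge absolutely if and only if
\[
E_u(x):=\int_{\R^n}\frac{|\delta u(x,h)|}{|h|^{n+2s}}\,dh<\infty .
\]
This is the least that one can ask of a classical solution, and it holds if $u$ is of class $C^{2s+\eps}$ near $x$.

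Caffarelli and Silvestre \cite{CS1} proved that, for smooth kernels, viscosity solutions are locally of class $C^{1,\alpha}$ with some small $\alpha>0$. Versions for rough kernels are due to Kriventsov \cite{K} and Serra \cite{S1}. For smooth kernels and $s\le\frac12$, solutions are therefore classical. For $s>\frac12$, the same conclusion is known if $I$ is concave or convex \cite{CS3,S2}.

For second order equations, solutions are classical in the plane by a theorem of Nirenberg \cite{Ni}. In higher dimensions this is false. Nadirashvili and Vl\u{a}du\c{t} \cite{NV1} found a nonclassical solution in $\R^{12}$, and they showed in \cite{NV2} that no interior regularity beyond $C^{1,\alpha}$ with small $\alpha$ holds in general. Together with Tkachev, they lowered the dimension to five \cite{NTV}. These examples rest on special cubic forms.

This leaves the following question: \emph{if $s>\frac12$, are viscosity solutions of $Iu=0$ always classical, at least in low dimensions?} To our knowledge, it has remained open for all $n$ and $s$. The closest nonlocal counterexample that we know of is due to Serra \cite{S2}. It shows that $C^{2s+\alpha}$ regularity can be destroyed by the interaction of rough kernels with merely bounded exterior data.

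We answer the question in the negative, for every $s>\frac12$ and every $n\ge1$. In fact, a solution can fail to be classical in every open set.

\begin{theorem}\label{thm-nowhere}
Let $n\ge1$, $s\in(0,1)$ and $\beta\in(0,1)$. There exist an Isaacs operator $I$ with smooth kernels and a bounded viscosity solution $u\in C^1(\R^n)$ of $Iu=0$ in $B_1$ with the following properties.
\begin{enumerate}
\item[(i)] There is no nonempty open subset of $B_1$ in which $u$ is of class $C^{1,\beta}$.
\item[(ii)] If $1+\beta\le2s$, then $E_u=\infty$ on a dense $G_\delta$ subset of $B_1$.
\end{enumerate}
\end{theorem}

Three consequences are worth noting. First, Nirenberg's theorem has no counterpart for the class \eqref{ell}--\eqref{smooth}, not even for $n=1$. Second, the exponent $\alpha$ in \cite{CS1} cannot be chosen independently of the constants in \eqref{ell} and \eqref{smooth}, whatever $n$ and $s$ are. Third, general Isaacs equations have no partial regularity on an open set. This should be compared with the theorem of Armstrong, Silvestre and Smart \cite{ASS}, by which solutions of second order equations with a $C^1$ nonlinearity are classical outside a small closed set.

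The kernels in Theorem~\ref{thm-nowhere} are not homogeneous. For $n=1$ this cannot be avoided, since every even homogeneous kernel on the line is a multiple of $|h|^{-1-2s}$. One may therefore ask whether scale invariance of the kernels restores regularity. Our second result shows that it does not.

\begin{theorem}\label{thm-stable}
Let $s\in(\frac12,1)$, let $m>\frac{4s}{2s-1}$ be an integer, and let $n\ge2m$ and $\frac{2}{m-2}<\beta<1$. There exist
\begin{itemize}
\item operators $L_1,\dots,L_Q$ with kernels $a_i(h/|h|)\,|h|^{-n-2s}$, where the functions $a_i\in C^\infty(S^{n-1})$ are even and $a_i\ge1$,
\item a function $F:\R^Q\to\R$ such that $Iu:=F(L_1u,\dots,L_Qu)$ is an Isaacs operator,
\item a bounded viscosity solution $u\in C^1(\R^n)$ of $Iu=0$ in $B_1$,
\end{itemize}
such that $E_u(0)=\infty$ and $u$ is not of class $C^{1,\beta}$ near the origin. If $n=2m$, then $u$ has compact support and is smooth in $\R^n\setminus\{0\}$.
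\end{theorem}

In particular, smooth data do not guarantee classical solvability.

\begin{corollary}\label{cor-dirichlet}
Let $I$ be the operator from Theorem~\ref{thm-stable} with $n=2m$. There is $g\in C^\infty_c(\R^n)$ such that the problem
\[
Iv=0\quad\text{in $B_1$},\qquad v=g\quad\text{in $\R^n\setminus B_1$}
\]
has no solution $v\in C(\R^n)\cap C^{2s+\eps}_{loc}(B_1)$ for any $\eps>0$.
\end{corollary}

\begin{remark}{\rm
The nonlinearities constructed here are Lipschitz continuous, and we do not claim that they can be chosen smooth. The constant $\Lambda$ is large and depends on $n$, $s$ and $\beta$. We do not claim that the dimensions in Theorem~\ref{thm-stable} are optimal; for homogeneous kernels, the question remains open in the remaining dimensions $n\ge2$.}
\end{remark}

Let us indicate how the examples are found. As in the work of Nadirashvili and Vl\u{a}du\c{t} \cite{NV1,NV2}, we construct the function first and the equation afterwards. It suffices that for any two points $x,y$ some admissible operator satisfies $Lu(x)\ge Lu(y)$. We obtain this property from a sum of bumps on nested scales. Every bump is paired with operators that see it as the dominant term, while the finer and the coarser bumps only contribute small errors. In Theorem~\ref{thm-nowhere}, these operators have kernels concentrated on a single annulus. A homogeneous kernel cannot select a scale, but it can select a direction. In Theorem~\ref{thm-stable}, we therefore use anisotropic bumps which shrink only slowly along the directions paired with their two predecessors.

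Section~\ref{sec-criterion} contains the criterion which produces the equation from the function. Theorem~\ref{thm-nowhere} is proved in Section~\ref{sec-nowhere}, and Section~\ref{sec-stable} is concerned with Theorem~\ref{thm-stable} and Corollary~\ref{cor-dirichlet}.

We write $B_r$ for the open ball of radius $r$ about the origin, $t_+:=\max\{t,0\}$, and $|T|$ for the operator norm of a linear map $T$. For functions on $\R$ or $\R^n$ we put
\[
\|f\|:=\sup|f|+\sup|\nabla f| .
\]

\section{A criterion for solving an Isaacs equation}\label{sec-criterion}

The following proposition is a nonlocal form of the extension principle used in \cite{NV1,NV2}. We formulate it for uniform limits of smooth functions, so that no computation at singular points will be needed later.

\begin{proposition}\label{prop-criterion}
Let $\cL$ be a nonempty family of operators whose kernels satisfy \eqref{ell}, and let $\Omega\subset\R^n$ be open. Let $u_j\in C^2(\R^n)$ be bounded together with their first and second derivatives, and suppose that each $u_j$ vanishes for large $|x_1|$. Assume that $u_j\to u$ uniformly in $\R^n$ and that, for every $j$,
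\begin{equation}\label{twopoint}
\sup_{L\in\cL}\bigl(Lu_j(x)-Lu_j(y)\bigr)\ge0\qquad\text{whenever $x\in\Omega$ or $y\in\Omega$.}
\end{equation}
Then there are an index set $\Phi$ and constants $c_{\phi,L}$ such that
\[
Iv:=\sup_{\phi\in\Phi}\,\inf_{L\in\cL}\bigl(Lv+c_{\phi,L}\bigr)
\]
is an Isaacs operator and $u$ is a viscosity solution of $Iu=0$ in $\Omega$.
\end{proposition}

\begin{proof}
Let $\Phi$ consist of the zero function and of all bounded measurable functions $\phi$ which are of class $C^2$ near $0$ and satisfy
\[
\phi\ge u(x+\cdot)\quad\text{in $\R^n$},\qquad \phi(0)=u(x)\qquad\text{for some $x\in\Omega$.}
\]
Define $\Psi$ in the same way with the reverse inequality. We claim that
\begin{equation}\label{separation}
\sup_{L\in\cL}\bigl(L\phi(0)-L\psi(0)\bigr)\ge0\qquad\text{for $\phi\in\Phi$, $\psi\in\Psi$.}
\end{equation}
Given $\phi\in\Phi$, we first find points $x_j$ with
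\begin{equation}\label{approx}
\sup_{L\in\cL}\bigl(Lu_j(x_j)-L\phi(0)\bigr)\le o(1)\qquad\text{as $j\to\infty$.}
\end{equation}
If $\phi=0$, this is possible because $E_{u_j}(x)\to0$ as $x_1\to\infty$. Otherwise, let $x\in\Omega$ be a point associated with $\phi$, and choose $r>0$ with $\phi\in C^2(\overline{B_{2r}})$. Let $z_j$ maximize $u_j(x+z)-\phi(z)-|z|^4$ over $\overline{B_{2r}}$. Then $z_j\to0$, so $x_j:=x+z_j\in\Omega$ for large $j$. Moreover,
\[
\delta u_j(x_j,h)\le\delta\bigl(\phi+|\cdot|^4\bigr)(z_j,h)\le C|h|^2\qquad\text{for $|h|\le r$ and large $j$.}
\]
The functions $h\mapsto(\delta u_j(x_j,h)-\delta\phi(0,h))_+$ are thus bounded by $C\min\{|h|^2,1\}$. They tend to zero pointwise, since $\delta u_j(x_j,h)\to\delta u(x,h)\le\delta\phi(0,h)$. By \eqref{ell} and dominated convergence, \eqref{approx} follows.

In the same way, we find points $y_j$ with $\sup_L(L\psi(0)-Lu_j(y_j))\le o(1)$, and $y_j\in\Omega$ for large $j$ unless $\psi=0$. If $\phi=\psi=0$, then \eqref{separation} is trivial. In all other cases, \eqref{twopoint} applies to $x_j$ and $y_j$ and yields \eqref{separation}.

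Now put $c_{\phi,L}:=-L\phi(0)$. By definition, $I\phi(0)\ge0$ for $\phi\in\Phi$, and \eqref{separation} gives $I\psi(0)\le0$ for $\psi\in\Psi$. Since $0\in\Phi\cap\Psi$, we have $I0=0$. It follows that $\inf_LLv\le Iv\le\sup_LLv$, so $I$ is finite on test functions. By translation invariance, the two inequalities for $\Phi$ and $\Psi$ are those required in Definition~\ref{def-visc}.
\end{proof}

\section{Solutions which are nowhere classical}\label{sec-nowhere}

In this section we fix $n\ge1$ and $s,\beta\in(0,1)$, and we put
\[
\gamma:=1+\tfrac\beta2 .
\]
All functions will depend on $x_1$ only, and we identify them with functions on $\R$. For a number $R>12$, to be fixed in Lemma~\ref{lem-window}, and $k\in\Z$, we write
\[
\ell_k:=R^{-k},\qquad S_k:=\ell_k^{\gamma-2s},\qquad d_k(x,y):=\min\Bigl\{1,\frac{|x-y|}{\ell_k}\Bigr\}.
\]
Note that $|f(x)-f(y)|\le2\|f\|\,d_0(x,y)$.

Let $b\in C^\infty_c(B_2\setminus\overline{B_1})$ be radial and nonnegative with $\int h_1^2\,b(h)\,dh=\frac12$. We denote by $A$ the operator with kernel $|h|^{-n-2s}$ and by $H_k$ the operator with kernel $\ell_k^{-n-2s}b(h/\ell_k)$. On functions of one variable they act by
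\[
Af(x)=c\int_\R\frac{\delta f(x,t)}{|t|^{1+2s}}\,dt,\qquad
H_kf(x)=\ell_k^{-2s}\int_{\R^n}\delta f(x,\ell_kh_1)\,b(h)\,dh,
\]
with $c=c(n,s)>0$. Since $H_k$ commutes with differentiation, we have
\begin{equation}\label{Hbounds}
\|H_kf\|\le C\ell_k^{-2s}\|f\|\qquad\text{and}\qquad\|H_kf\|\le C\ell_k^{2-2s}\|f''\|,
\end{equation}
where $C$ does not depend on $k$ and $R$.

Next, we fix $\varphi\in C^\infty_c((-4,4))$ with $\varphi(z)=z^2+\frac13z^3$ for $|z|\le3$. Then $\delta\varphi(z,t)=2t^2(1+z)$ for $|z|\le1$ and $|t|\le2$, and therefore
\begin{equation}\label{profile}
H_0\varphi(z)=1+z\quad\text{for $|z|\le1$},\qquad H_0\varphi(z)=0\quad\text{for $|z|\ge6$.}
\end{equation}
Our building blocks are the finite alternating sums
\[
W_{p,N}:=\sum_{k=p}^Nw_k,\qquad w_k(x):=(-1)^k\ell_k^\gamma\,\varphi(x/\ell_k),\qquad p\le N.
\]
The first lemma says that $H_k$ essentially sees only the term $w_k$.

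\begin{lemma}\label{lem-window}
If $R$ is sufficiently large, then for all $p\le k\le N$ there is a function $g$ with $\|g\|\le\frac18$ and
\[
(H_kW_{p,N})(\ell_kz)=(-1)^kS_k\bigl(H_0\varphi(z)+g(z)\bigr)\qquad\text{for $z\in\R$.}
\]
\end{lemma}

\begin{proof}
By scaling, the identity holds with $g=\sum H_0w_j$, where the sum runs over $p-k\le j\le N-k$ with $j\ne0$. For $j\ge1$ we have $\|w_j\|\le CR^{-j(\gamma-1)}$ and $\|w_{-j}''\|\le CR^{-j(2-\gamma)}$. Since $1<\gamma<2$, the claim follows from \eqref{Hbounds}.
\end{proof}

From now on $R$ is fixed, and constants may depend on it. Then $\|W_{p,N}\|\le C$ for $0\le p\le N$. We measure the effect of the operators $H_k$ on a pair of points by
\[
\Sigma_{p,N}[f](x,y):=\sum_{k=p}^N\bigl(H_kf(x)-H_kf(y)\bigr)_+ .
\]

\begin{lemma}\label{lem-chain}
Let $p\le N$, $W=W_{p,N}$ and $x,y\in\R$.
\begin{enumerate}
\item[(i)] If $p+3\le k\le N$ and $\min\{|x|,|y|\}\le\ell_k/2$, then
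\[
S_k\,d_k(x,y)\le C\,\Sigma_{k-3,k}[W](x,y).
\]
\item[(ii)] We have
\[
|AW(x)-AW(y)|\le C_0\,\Sigma_{p,N}[W](x,y)+C_p\,d_0(x,y).
\]
\end{enumerate}
The constants $C$ and $C_0$ do not depend on $p$, $k$ and $N$, and $C_p$ does not depend on $N$.
\end{lemma}

\begin{proof}
We abbreviate $d_i=d_i(x,y)$ and $\Delta_i:=H_iW(x)-H_iW(y)$.

(i) It suffices to show that $\Delta_i\ge cS_kd_k$ for some $i\in\{k-3,\dots,k\}$ and $\Delta_i\le-cS_kd_k$ for some $i$ in the same range. This assertion is symmetric in $x$ and $y$, so we may assume that $|y|\le|x|$ and $x\ne y$. Then $|y|\le\ell_i/2$ for all four indices $i$.

We say that $i$ is of the first kind if $|x|\le\ell_i/2$, and of the second kind if $|x|\ge6\ell_i$. By \eqref{profile} and Lemma~\ref{lem-window},
\begin{align*}
(-1)^i\operatorname{sign}(x-y)\,\Delta_i&\ge\tfrac78S_id_i&&\text{if $i$ is of the first kind,}\\
-(-1)^i\Delta_i&\ge\bigl(\tfrac12-\tfrac14\bigr)S_i\ge\tfrac14S_id_i&&\text{if $i$ is of the second kind.}
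\end{align*}
Since $R>12$, at most one index is of neither kind, and the indices of each kind are consecutive. Among four consecutive indices we thus find two adjacent ones of the same kind. For these two, the numbers $\Delta_i$ have opposite signs. As $S_id_i\ge cS_kd_k$ for $|i-k|\le3$, the assertion follows.

(ii) We have $Aw_k(z)=(-1)^kS_k(A\varphi)(z/\ell_k)$. Since $\varphi\in C^\infty_c(\R)$, this gives
\begin{align}
|Aw_k(x)-Aw_k(y)|&\le CS_kd_k,\label{Aw1}\\
|Aw_k(z)|+|z|\,|(Aw_k)'(z)|&\le C\ell_k^{\gamma+1}|z|^{-1-2s}\qquad\text{for $z\ne0$.}\label{Aw2}
\end{align}
Let $j$ be the largest index in $\{p,\dots,N\}$ with $\min\{|x|,|y|\}\le\ell_j/2$, and put $j=p-1$ if there is none. If $j<N$, then $x$ and $y$ lie in the set $\{|z|>\ell_{j+1}/2\}$. By \eqref{Aw2}, the function $f:=\sum_{k=j+1}^NAw_k$ satisfies $|f|+\ell_j|f'|\le CS_j$ on this set. Hence
\[
|f(x)-f(y)|\le CS_jd_j .
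\]
Here we used the bound for $f'$ if $x$ and $y$ have the same sign and $|x-y|\le\ell_j$; in all other cases $d_j\ge1/R$, and the bound for $f$ suffices. Together with \eqref{Aw1}, we obtain
\[
|AW(x)-AW(y)|\le C\sum_{k=p-1}^{j}S_kd_k .
\]
The terms with $k\le p+2$ are bounded by $C_pd_0$. By (i), the remaining terms add up to at most $C\Sigma_{p,N}[W](x,y)$.
\end{proof}

The important feature of Lemma~\ref{lem-chain}(ii) is that the error term does not depend on the length of the sum. We can therefore place arbitrarily long sums at a dense set of points without increasing the ellipticity constant.

\begin{proposition}\label{prop-induction}
Let $(z_j)_{j\ge1}$ be a dense sequence in $(-1,1)$. There exist $M>0$, integers $-1=N_0<N_1<\dots$ and functions $U_j\in C^\infty_c(\R)$, $j\ge0$, which converge in the norm $\|\cdot\|$ to a function $U$ and have the following properties.
\begin{enumerate}
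\item[(i)] If $j\ge0$ and $\min\{|x|,|y|\}\le1$, then
\begin{equation}\label{invariant}
|AU_j(x)-AU_j(y)|+2^{-j}d_0(x,y)\le M\,\Sigma_{-4,N_j}[U_j](x,y).
\end{equation}
\item[(ii)] For $j\ge1$ we have $|H_{N_j}U(z_j)|\ge j\,\ell_{N_j}^{1+\beta-2s}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U_0:=W_{-4,-1}$. Since $\ell_{-1}/2\ge1$, Lemma~\ref{lem-chain}(i) with $k=-1$ gives
\[
d_0(x,y)\le C\,\Sigma_{-4,-1}[U_0](x,y)\qquad\text{if $\min\{|x|,|y|\}\le1$.}
\]
Moreover, $\|AU_0\|<\infty$. Hence we can fix $M\ge C_0$ such that \eqref{invariant} holds for $j=0$.

Suppose that $f:=U_{j-1}$ and $N_{j-1}$ have been constructed. We put
\[
U_j:=f+\eps_jW,\qquad W:=W_{p,N_j}(\cdot-z_j),
\]
where $p>N_{j-1}$, $\eps_j>0$ and $N_j\ge p$ will be chosen in this order. The inequality $(t+t')_+\ge t_+-|t'|$ shows that
\[
\Sigma_{-4,N_j}[U_j]\ge\Sigma_{-4,N_{j-1}}[f]+\eps_j\Sigma_{p,N_j}[W]
-2\Bigl(\sum_{k\ge p}\|H_kf\|+\eps_j\sum_{k=-4}^{N_{j-1}}\|H_kW\|\Bigr)d_0 .
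\]
We apply the induction hypothesis to $f$ and Lemma~\ref{lem-chain}(ii) to $W$, and we use \eqref{Hbounds} and $\|W\|\le C$. For $\min\{|x|,|y|\}\le1$, this yields
\[
M\,\Sigma_{-4,N_j}[U_j](x,y)\ge|AU_j(x)-AU_j(y)|+\bigl(2^{1-j}-e\bigr)d_0(x,y)
\]
with
\[
e:=CM\|f''\|\sum_{k\ge p}\ell_k^{2-2s}+\eps_j\Bigl(C_p+CM\sum_{k=-4}^{N_{j-1}}\ell_k^{-2s}\Bigr).
\]
The number $e$ does not depend on $N_j$. We choose $p$ so large and then $\eps_j$ so small that
\[
e\le2^{-j}\qquad\text{and}\qquad\eps_j\le2^{-j}\ell_{N_{j-1}}^2 .
\]
Then \eqref{invariant} holds for every choice of $N_j\ge p$. The second condition, imposed at all later steps, also guarantees that the sequence converges to some $U$ with $\|U-U_j\|\le C\ell_{N_j}^2$.

It remains to choose $N_j$. With $\ell:=\ell_{N_j}$, Lemma~\ref{lem-window}, \eqref{profile} and \eqref{Hbounds} give
\[
|H_{N_j}U(z_j)|\ge\ell^{-2s}\Bigl(\tfrac78\eps_j\ell^\gamma-C\bigl(1+\|f''\|\bigr)\ell^2\Bigr),
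\]
where $C$ does not depend on $N_j$ or on the later choices. Since $\gamma<1+\beta<2$, we obtain (ii) by taking $N_j$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-nowhere}]
Let $M$, $U_j$ and $U$ be given by Proposition~\ref{prop-induction}, and let $\cL$ be the family of operators
\[
A+\sum_{k\ge-4}t_kH_k\qquad\text{with $0\le t_k\le M$.}
\]
The kernels of the operators $H_k$ are rescalings of $b$ with disjoint supports. Hence the kernels of $\cL$ satisfy \eqref{ell} and \eqref{smooth}.

Given $j$ and $x,y\in\R$ with $\min\{|x|,|y|\}\le1$, we choose $t_k=M$ if $k\le N_j$ and $H_kU_j(x)>H_kU_j(y)$, and $t_k=0$ otherwise. By \eqref{invariant}, the resulting operator satisfies $LU_j(x)\ge LU_j(y)$. Thus \eqref{twopoint} holds for the functions $x\mapsto U_j(x_1)$ and $\Omega=B_1$. By Proposition~\ref{prop-criterion}, $u(x):=U(x_1)$ solves an Isaacs equation in $B_1$ whose linear operators belong to $\cL$.

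Suppose that $u$ is of class $C^{1,\beta}$ in a nonempty open subset of $B_1$. Then there is an open interval $J\subset(-1,1)$ such that $|\delta U(z,t)|\le C|t|^{1+\beta}$ for $z\in J$ and small $|t|$. Consequently, $|H_kU(z)|\le C\ell_k^{1+\beta-2s}$ for $z\in J$ and large $k$. Since $J$ contains infinitely many of the points $z_j$, this contradicts Proposition~\ref{prop-induction}(ii), and (i) is proved.

Now let $1+\beta\le2s$. If $x_1=z_j$, then $E_u(x)\ge c|H_{N_j}U(z_j)|\ge cj$. By Fatou's lemma, $E_u$ is lower semicontinuous. Hence, for every $t>0$, the set $\{x\in B_1:E_u(x)>t\}$ is open and dense in $B_1$, and (ii) follows from Baire's theorem.
\end{proof}

\section{Equations with homogeneous kernels}\label{sec-stable}

Let $s$, $m$ and $\beta$ be as in Theorem~\ref{thm-stable}. Until the end of the construction we assume that $n=2m$, and we write
\[
\R^n=P_0\oplus\dots\oplus P_{m-1},
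\]
where the $P_i$ are mutually orthogonal copies of $\R^2$. For $v\in\R^n$ we consider the one-dimensional operator
\[
D_vf(x):=\int_0^\infty\delta f(x,rv)\,\frac{dr}{r^{1+2s}} .
\]
For $t>0$ and invertible linear maps $T$ we have
\begin{equation}\label{covariance}
D_{tv}=t^{2s}D_v,\qquad D_v(f\circ T)=(D_{Tv}f)\circ T .
\end{equation}
If $f\in C^\infty_c(\R^n)$, then $\|D_vf\|\le C_f|v|^{2s}$, the map $v\mapsto D_vf$ is continuous with respect to $\|\cdot\|$, and $D_vf(x)\to0$ as $|x|\to\infty$.

If $b\in C^\infty_c(\R^n\setminus\{0\})$ is nonnegative, the substitution $h=rv$ shows that the operator $\int D_v\,b(v)\,dv$ has the kernel
\begin{equation}\label{kernel}
|h|^{-n-2s}\int_0^\infty\frac{b(th/|h|)+b(-th/|h|)}{2}\,t^{n-1+2s}\,dt .
\end{equation}
This kernel is even, nonnegative, homogeneous and smooth away from the origin. In the same way, the operator $A$ with kernel $|h|^{-n-2s}$ is given by $A=(n+2s)\int_{B_1}D_v\,dv$.

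We start with the profile which replaces $\varphi$.

\begin{lemma}\label{lem-profile}
There exist $\psi\in C^\infty_c(\R^n\setminus\overline{B_1})$, unit vectors $\theta_1,\dots,\theta_{2n}\in P_0$ and $c_0>0$ such that, for all $x,y\in B_1$,
\begin{align}
\max_{1\le i\le2n}\bigl(D_{\theta_i}\psi(x)-D_{\theta_i}\psi(y)\bigr)&\ge c_0|x-y|,\label{slope}\\
D_{\theta_1}\psi(x)\le-c_0,\qquad D_{\theta_2}\psi(x)&\ge c_0 .\label{value}
\end{align}
\end{lemma}

\begin{proof}
Choose pairwise nonparallel unit vectors $\theta_i\in P_0$, and small balls $V_i$ centered at $\theta_i$ such that $\overline{V_i}$ does not meet the line $\R\theta_l$ for $l\ne i$. If $f\in C^\infty_c(V_i)$, then $D_{\theta_l}f$ and its gradient vanish at the origin for $l\ne i$. Moreover,
\[
D_{\theta_i}f(0)=\int_0^\infty f(r\theta_i)\,\frac{dr}{r^{1+2s}},\qquad
\nabla D_{\theta_i}f(0)=\int_0^\infty\nabla f(r\theta_i)\,\frac{dr}{r^{1+2s}} .
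\]
These $n+1$ functionals are linearly independent on $C^\infty_c(V_i)$. Indeed, the component of the gradient along $\theta_i$ equals $(1+2s)\int_0^\infty f(r\theta_i)r^{-2-2s}\,dr$, and the other components only involve transversal derivatives of $f$.

Adding suitable functions supported in the balls $V_i$, we thus obtain $\psi$ such that $D_{\theta_i}\psi(0)=(-1)^i$ and the vectors $\nabla D_{\theta_i}\psi(0)$ run through $\pm e_1,\dots,\pm e_n$. By continuity, \eqref{slope} and \eqref{value} hold in a small ball about the origin whose closure does not meet $\supp\psi$. A dilation turns this ball into $B_1$.
\end{proof}

We fix $\rho>1$ with $\supp\psi\subset B_\rho$. By the assumptions on $m$ and $\beta$, we can also fix $\eta\in(0,1)$ so small that
\[
\gamma:=\frac{m(1+2\eta)}{m-2+2\eta}<\min\{2s,1+\beta\}.
\]
For a small parameter $\eps>0$ we put
\[
\kappa:=\eps^\eta,\qquad q:=\bigl(\kappa^2\eps^{m-2}\bigr)^{1/m},\qquad a:=\eps\kappa^2=q^\gamma .
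\]
Then $\eps<q<\kappa$, and we always assume that $\kappa\rho\le\frac12$. Let $T$ be the linear map which sends $P_i$ onto $P_{i+1}$, with indices modulo $m$, and acts as multiplication by
\[
\eps\quad\text{if $0\le i\le m-3$},\qquad\qquad\kappa\quad\text{if $i=m-2$ or $i=m-1$.}
\]
Then $|T|=\kappa$, $|T^{-1}|=\eps^{-1}$ and $T^m=q^m\,\mathrm{Id}$. For unit vectors $\theta\in P_0$ we have
\begin{equation}\label{frozen}
|T^{-1}\theta|=\kappa^{-1},\qquad|T^{-2}\theta|=\kappa^{-2},\qquad|T^j\theta|\le q^j\quad\text{for $j\ge0$.}
\end{equation}
The last inequality holds because, starting from $P_0$, the factors $\eps$ come first in each period. For $j\in\Z$ and $N\ge1$ we now define
\[
Z_j:=T^jB_1,\qquad\psi_j:=a^j\,\psi\circ T^{-j},\qquad u_N:=\sum_{k=0}^N\psi_k .
\]
The ellipsoids $Z_j$ decrease as $j$ increases, and
\begin{equation}\label{supports}
\supp\psi_j\subset T^{j-1}B_{1/2}\setminus Z_j,\qquad\|\psi_j\|\le C\kappa^{2j}\quad\text{for $j\ge0$.}
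\end{equation}
The next lemma is the counterpart of Lemma~\ref{lem-window}. We write $S_k:=a^kq^{-2sk}$.

\begin{lemma}\label{lem-stable}
If $\eps$ is sufficiently small, there exist $C_1>0$ and operators $H_{k,i}$, $k\ge0$, $1\le i\le2n$, which have kernels of the form \eqref{kernel}, depend on $k$ only modulo $m$, and have the following property. For all $0\le k\le N$ and $1\le i\le 2n$ there are functions $e$ and $f$ with $\|e\|\le c_0/8$ and $\|f\|\le C_1$ such that
\begin{equation}\label{rescaled}
(H_{k,i}u_N)(T^kz)=S_k\bigl(D_{\theta_i}\psi(z)+e(z)\bigr),\qquad(Au_N)(T^kz)=S_kf(z)
\end{equation}
for all $z\in\R^n\setminus Z_2$. If $k\ge N-2$, then \eqref{rescaled} holds for all $z\in\R^n$.
\end{lemma}

\begin{proof}
For $v\ne0$ we put $r(v):=1/(2|T^{-2}v|)$ and
\[
g_{j,v}(z):=\begin{cases}
D_v\psi_j(z),&j\le2,\\[1mm]
\displaystyle\int_{r(v)}^\infty\bigl(\psi_j(z+rv)+\psi_j(z-rv)\bigr)\frac{dr}{r^{1+2s}},&j\ge3 .
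\end{cases}
\]
If $j\ge3$, then $\psi_j$ is supported in $T^2B_{1/2}$ by \eqref{supports}. For $z\notin Z_2$ and $|r|<r(v)$, the point $z+rv$ lies outside this set. Therefore
\begin{equation}\label{agree}
g_{j,v}=D_v\psi_j\quad\text{in $\R^n\setminus Z_2$}\qquad\text{for all $j\in\Z$.}
\end{equation}
By \eqref{covariance} and \eqref{supports}, we have
\begin{equation}\label{gbounds}
\|g_{j,v}\|\le C\begin{cases}
a^j\,|T^{-j}v|^{2s},&j\le0,\\
\kappa^{2j}\,|T^{-j}v|^{2s},&j=1,2,\\
\kappa^{2j}\,|T^{-2}v|^{2s},&j\ge3,
\end{cases}
\end{equation}
where $C$ does not depend on $\eps$, $j$ and $v$. For $v=\theta_i$, it follows from \eqref{frozen} that
\[
\sum_{j\ne0}\|g_{j,\theta_i}\|\le C\Bigl(\sum_{l\ge1}q^{(2s-\gamma)l}+\kappa^{2-2s}+\kappa^{4-4s}+\sum_{j\ge3}\kappa^{2j-4s}\Bigr).
\]
Since $\gamma<2s<2$, the right hand side tends to zero with $\eps$. From now on, $\eps$ is so small that this sum is at most $c_0/16$ for all $i$.

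The maps $q^{-k}T^k$ are periodic in $k\in\Z$. Hence $|T^lv|\le C_\eps q^l|v|$ for $l\ge0$, and \eqref{gbounds} shows that the series $\sum_{j\in\Z}\|g_{j,v}\|$ is bounded and converges uniformly for $v$ in bounded subsets of $\R^n\setminus\{0\}$. Each $g_{j,v}$ depends continuously on $v\ne0$ with respect to $\|\cdot\|$. We can therefore choose smooth probability densities $b_i$, supported so close to $\theta_i$ that
\[
\sum_{j\in\Z}\|g_{j,v}-g_{j,\theta_i}\|\le\frac{c_0}{16}\qquad\text{for $v\in\supp b_i$.}
\]
We define
\[
H_{k,i}:=\int_{\R^n}D_{q^{-k}T^kv}\,b_i(v)\,dv .
\]
These operators are $m$-periodic in $k$, and a linear substitution shows that their kernels are of the form \eqref{kernel}. Since $u_N\circ T^k=a^k\sum_{j=-k}^{N-k}\psi_j$, we infer from \eqref{covariance} that
\begin{align*}
(H_{k,i}u_N)(T^kz)&=S_k\int_{\R^n}\sum_{j=-k}^{N-k}D_v\psi_j(z)\,b_i(v)\,dv,\\
(Au_N)(T^kz)&=S_k\,(n+2s)\int_{B_1}\sum_{j=-k}^{N-k}D_{q^kT^{-k}v}\psi_j(z)\,dv .
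\end{align*}
In both formulas we replace each term $D_{v'}\psi_j$ by $g_{j,v'}$. By \eqref{agree}, this changes nothing outside $Z_2$, and it changes nothing at all if $N-k\le2$. As $g_{0,\theta_i}=D_{\theta_i}\psi$, the first formula gives $\|e\|\le c_0/16+c_0/16$. The vectors $q^kT^{-k}v$ in the second formula stay in a bounded set, which gives $\|f\|\le C_1$.
\end{proof}

We now fix $\eps$ as in Lemma~\ref{lem-stable} and so small that, in addition,
\begin{equation}\label{far}
|D_{\theta_i}\psi(z)|\le\frac{c_0}4\qquad\text{for $|z|\ge\kappa^{-1}$ and $i=1,2$.}
\end{equation}

\begin{proposition}\label{prop-stable}
Let $M:=4C_1/c_0$, $N\ge1$, and let $x,y\in\R^n$ be such that $x\in Z_1$ or $y\in Z_1$. Then there exist $k$ and $i$ with
\[
|Au_N(x)-Au_N(y)|\le M\bigl(H_{k,i}u_N(x)-H_{k,i}u_N(y)\bigr).
\]
\end{proposition}

\begin{proof}
Let $j$ be the largest index in $\{1,\dots,N\}$ such that $Z_j$ contains at least one of the two points. If $j<N$, then neither point lies in $Z_{j+1}$. Hence, for both $k=j-1$ and $k=j$, the identities \eqref{rescaled} hold at $\tilde x:=T^{-k}x$ and $\tilde y:=T^{-k}y$. If $j=N$, they hold at these points as well, since then $k\ge N-2$.

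Suppose first that both points lie in $Z_{j-1}$. We take $k=j-1$, so that $\tilde x,\tilde y\in B_1$. By \eqref{slope} and \eqref{rescaled}, there is an index $i$ with
\[
H_{k,i}u_N(x)-H_{k,i}u_N(y)\ge\tfrac78c_0S_k|\tilde x-\tilde y|,
\]
whereas $|Au_N(x)-Au_N(y)|\le C_1S_k|\tilde x-\tilde y|$.

Otherwise, one point lies in $Z_j$ and the other one outside $Z_{j-1}$. We then take $k=j$. One of the points $\tilde x,\tilde y$ lies in $B_1$. The other one, say $z$, satisfies $|Tz|\ge1$ and thus $|z|\ge\kappa^{-1}$. We choose $i=2$ if $\tilde x\in B_1$ and $i=1$ if $\tilde y\in B_1$. By \eqref{value}, \eqref{far} and \eqref{rescaled},
\[
H_{k,i}u_N(x)-H_{k,i}u_N(y)\ge\Bigl(c_0-\frac{c_0}4-\frac{c_0}4\Bigr)S_k=\frac{c_0}2S_k,
\]
whereas $|Au_N(x)-Au_N(y)|\le2C_1S_k$. In both cases the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-stable}]
Let first $n=2m$, and let $L_1,\dots,L_Q$ be the finitely many operators $A+MH_{k,i}$. Their kernels have the required form. By \eqref{supports}, the functions $u_N$ converge in the norm $\|\cdot\|$ to
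\[
u_\infty:=\sum_{k\ge0}\psi_k ,
\]
which has compact support and is smooth away from the origin. By Proposition~\ref{prop-stable}, the functions $u_N$ satisfy \eqref{twopoint} for $\cL=\{L_1,\dots,L_Q\}$ and $\Omega=Z_1\supset B_\eps$. Since the kernels are homogeneous, the functions $u_N(\eps\,\cdot)$ satisfy \eqref{twopoint} for $\Omega=B_1$. Proposition~\ref{prop-criterion} now shows that $u:=u_\infty(\eps\,\cdot)$ solves $F(L_1u,\dots,L_Qu)=0$ in $B_1$, where
\[
F(\xi):=\sup_{\phi\in\Phi}\,\min_{1\le l\le Q}\bigl(\xi_l+c_{\phi,L_l}\bigr).
\]

It remains to examine the origin. We have $u_\infty(0)=0$ and, by \eqref{supports}, $u_\infty(T^kh)=a^k\psi(h)$ for $k\ge0$ and $1\le|h|<\rho$. Since $T^m=q^m\,\mathrm{Id}$ and $a=q^\gamma$, it follows that
\[
\delta u_\infty(0,q^{mk}h)=q^{mk\gamma}\,\delta\psi(0,h)\qquad\text{for $k\ge0$ and $1\le|h|<\rho$.}
\]
The function $\delta\psi(0,\cdot)$ is supported in this annulus, and it does not vanish identically by \eqref{value}. As $\gamma<1+\beta$, the function $u_\infty$ is not of class $C^{1,\beta}$ near the origin. As $\gamma<2s$, we also have
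\[
E_{u_\infty}(0)\ge q^{mk(\gamma-2s)}E_\psi(0)\to\infty\qquad\text{as $k\to\infty$.}
\]
Both properties carry over to $u$.

If $n>2m$, we regard $u_N$ and $u$ as functions on $\R^{2m}\times\R^{n-2m}$ which do not depend on the second variable. Each $H_{k,i}$ has the form $\int D_v\,b(v)\,dv$. We replace $b(v)$ by $b(v)\chi(v')$, where $\chi\in C^\infty_c(\R^{n-2m})$ is a probability density. The new operator has a kernel of the form \eqref{kernel} in $\R^n$, and it acts on our functions in the same way as $H_{k,i}$. The operator with kernel $|h|^{-n-2s}$ acts on them as a positive multiple of $A$, and $E_u(0)$ is multiplied by the same constant. After adjusting $M$, the above argument applies without change.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-dirichlet}]
Let $u$ be the solution from Theorem~\ref{thm-stable}, and choose $g\in C^\infty_c(\R^n)$ with $g=u$ in $\R^n\setminus B_1$. A solution $v\in C(\R^n)\cap C^{2s+\eps}_{loc}(B_1)$ of the Dirichlet problem is also a viscosity solution. By the comparison principle \cite[Theorem 5.2]{CS1}, two bounded continuous viscosity solutions of $Iv=0$ in $B_1$ which agree outside $B_1$ coincide. Hence $v=u$. This is impossible, since $E_v(0)<\infty$ and $E_u(0)=\infty$.
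\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} S. N. Armstrong, L. Silvestre and C. K. Smart, Partial regularity of solutions of fully nonlinear, uniformly elliptic equations, {\it Comm. Pure Appl. Math.} 65 (2012), 1169--1184.

\bibitem{CS1} L. Caffarelli and L. Silvestre, Regularity theory for fully nonlinear integro-differential equations, {\it Comm. Pure Appl. Math.} 62 (2009), 597--638.

\bibitem{CS2} L. Caffarelli and L. Silvestre, Regularity results for nonlocal equations by approximation, {\it Arch. Ration. Mech. Anal.} 200 (2011), 59--88.

\bibitem{CS3} L. Caffarelli and L. Silvestre, The Evans--Krylov theorem for nonlocal fully nonlinear equations, {\it Ann. of Math.} 174 (2011), 1163--1187.

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, {\it Integro-Differential Elliptic Equations}, Progress in Mathematics 350, Birkh\"auser, 2024.

\bibitem{K} D. Kriventsov, $C^{1,\alpha}$ interior regularity for nonlinear nonlocal elliptic equations with rough kernels, {\it Comm. Partial Differential Equations} 38 (2013), 2081--2106.

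\bibitem{NTV} N. Nadirashvili, V. Tkachev and S. Vl\u{a}du\c{t}, A non-classical solution to a Hessian equation from Cartan isoparametric cubic, {\it Adv. Math.} 231 (2012), 1589--1597.

\bibitem{NV1} N. Nadirashvili and S. Vl\u{a}du\c{t}, Nonclassical solutions of fully nonlinear elliptic equations, {\it Geom. Funct. Anal.} 17 (2007), 1283--1296.

\bibitem{NV2} N. Nadirashvili and S. Vl\u{a}du\c{t}, Singular solutions of Hessian fully nonlinear elliptic equations, {\it Adv. Math.} 228 (2011), 1718--1741.

\bibitem{Ni} L. Nirenberg, On nonlinear elliptic partial differential equations and H\"older continuity, {\it Comm. Pure Appl. Math.} 6 (1953), 103--156.

\bibitem{S1} J. Serra, Regularity for fully nonlinear nonlocal parabolic equations with rough kernels, {\it Calc. Var. Partial Differential Equations} 54 (2015), 615--629.

\bibitem{S2} J. Serra, $C^{\sigma+\alpha}$ regularity for concave nonlocal fully nonlinear elliptic equations with rough kernels, {\it Calc. Var. Partial Differential Equations} 54 (2015), 3571--3601.

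\end{thebibliography}

\end{document}
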